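\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Ramification conjecture}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Ram}{\operatorname{Ram}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\const}{\mathrm{const}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\parbf}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\parit}[1]{\medskip\noindent\textit{#1}}

\begin{document}
\title{Ramification conjecture for complex actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the ramification conjecture of Panov and Petrunin for all actions that preserve a complex structure, in every dimension. In particular, the universal cover of $\CC^n$ branched along the mirrors of a finite complex reflection group is $\CAT(0)$. This settles Allcock's conjecture and the conjecture of Charney and Davis on the Deligne complex. We deduce the ramification conjecture for irreducible finite rotation groups in dimensions at least $9$.

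The proof shrinks the link of the branched cover to a point through locally $\CAT(1)$ metrics.
\end{abstract}

\section{Introduction}

\parbf{Ramification conjecture.}
Suppose that a group $\Gamma$ acts on $\RR^m$ properly discontinuously by orientation-preserving isometries. A plane of codimension $2$ fixed by a non-trivial element is called a \emph{hyperline}, and that element is called a \emph{rotation}. Let $W_\Gamma$ be the complement of the hyperlines and $\tilde W_\Gamma$ its universal cover, with the induced length metric. The completion of $\tilde W_\Gamma$ is the \emph{ramification} $\Ram_\Gamma$. Panov and Petrunin \cite{PP} proposed the following.

\begin{conjecture}\label{conj}
\textup{(a)} $\Ram_\Gamma$ is $\CAT(0)$.

\textup{(b)} The inclusion $\tilde W_\Gamma\hookrightarrow\Ram_\Gamma$ is a homotopy equivalence.
\end{conjecture}

They proved it for orientation-preserving subgroups of real reflection groups, for $\Gamma\cong\mathbb Z_2^k$, for $m\le3$, and for complex actions on $\CC^2$. We remove the restriction on dimension from the last case.

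\begin{theorem}\label{main}
The ramification conjecture holds for every action $\Gamma\curvearrowright\RR^{2n}$ that preserves a complex structure.
\end{theorem}

For complexified finite Coxeter groups, part (a) is Allcock's conjecture \cite[Conjecture 1.4]{allcock}. It was open already for the symmetric group permuting the coordinates of $\CC^4$. For symmetric groups, Panov and Petrunin \cite{PP2} recently proved the weaker statement that the ramification has no geodesic loops.

Allcock showed that his conjecture implies that of Charney and Davis \cite[Conjecture 3]{CD}, so we get the following.

\begin{corollary}
The spherical Deligne complex of every finite Coxeter group is $\CAT(1)$. Consequently, the Deligne complex of every Artin group is $\CAT(0)$ in the Moussong metric.
\end{corollary}

Among irreducible groups of rank at least $3$, the first statement was known for $A_3$, by Charney \cite{charney}, and for $B_3$, by Goldman and Herron \cite{GH}. The conditional results of \cite{allcock} on moduli of K3 surfaces and on unimodal singularities become unconditional.

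We also get new proofs of two known theorems, neither of which is used here. One is the asphericity of complements of complex reflection arrangements, completed by Bessis \cite{bessis} after work of Deligne and others. The other is the $K(\pi,1)$ conjecture for Artin groups, recently proved in \cite{openai}.

Theorem~\ref{main} has consequences for real actions too.

\begin{theorem}\label{real}
The ramification conjecture holds for every irreducible finite group $\Gamma<\mathrm{SO}(m)$ generated by rotations, provided $m\ge9$.
\end{theorem}

\parbf{About the proof.}
We have to show that the link of the ramification is $\CAT(1)$. By induction it is locally $\CAT(1)$. Two distinct local geodesics of length $<\pi$ with common ends cannot disappear while the metric decreases continuously through locally $\CAT(1)$ metrics. So it suffices to shrink the link to a point in this way.

The metrics are the flat K\"ahler cone metrics of Couwenberg, Heckman and Looijenga \cite{CHL}, whose angles around the mirrors decrease with a parameter $t$. In the linear coordinates these metrics are not monotone in $t$. We show that they become monotone after a Moser-type isotopy. This reduces to an inequality for the Hessian of the K\"ahler potential (Theorem~\ref{hessian}), the main technical result of the paper.

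The stability of short geodesics goes back to Bowditch \cite{bowditch}. Following a short closed geodesic under a deformation of the metric was suggested in the postscript of \cite{PP2}; there the deformation changes the masses of the strings of a braid.

\section{More questions and observations}

We do not prove Conjecture~\ref{conj} in full. Groups generated by rotations were classified by Lange and Mikha\^ilova \cite{LM}. Among the irreducible ones, our arguments leave out nine groups in dimensions $5$ to $8$ and some groups in dimension $4$. They also leave out some reducible groups, such as the Coxeter group $H_3$ acting on the sum of its two reflection representations.

Proposition~\ref{shrink} does not involve a complex structure. It would be interesting to know whether the links of the remaining groups can be shrunk as well.

\section{Preliminaries}

We use the standard results on $\CAT$ spaces from \cite{AKP,BH}. If the completion of a simply connected length space is locally $\CAT(1)$, then it is simply connected. Indeed, each loop can be approximated by loops in the original space, and sufficiently close loops are homotopic.

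\parbf{Local geodesics.}
All homotopies of paths will fix the ends.

\begin{proposition}\label{straight}
Let $Y$ be a complete locally $\CAT(1)$ length space. To each path $\alpha$ of length $<\pi$ one can assign a local geodesic $\gamma_\alpha$ with the same ends so that the following holds.
\begin{enumerate}
\item[(i)] $\alpha$ is homotopic to $\gamma_\alpha$ through paths no longer than $\alpha$.
\item[(ii)] $\gamma_\alpha$ does not change under homotopies through paths of length $<\pi$.
\item[(iii)] If $\gamma_\alpha$ depends only on the ends of $\alpha$, then $Y$ is $\CAT(1)$.
\end{enumerate}
\end{proposition}

This is contained in the proof of the globalization theorem in \cite[Chapter 9]{AKP}. Namely, a local geodesic of length $<\pi$ deforms uniquely and continuously with its ends. There is a unique continuous family of local geodesics $\gamma_s$ from $\alpha(0)$ to $\alpha(s)$ that starts with the constant one, and $\gamma_s$ is no longer than $\alpha|_{[0,s]}$. Set $\gamma_\alpha=\gamma_1$; then (i) and (ii) follow. In (iii), points at distance $<\pi$ are joined by unique geodesics depending continuously on the ends, so Alexandrov's patchwork applies.

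\parbf{Allcock's lemma.}
We use the form of \cite[Lemma 6.2]{allcock} given in \cite{PP}.

\begin{lemma}\label{allcock}
Let $\mathcal K$ be a subcomplex of codimension $\ge1$ in a pure finite-dimensional simplicial complex $\mathcal S$. If the link in $\mathcal S$ of every simplex of $\mathcal K$ is contractible, then $\mathcal S\setminus\mathcal K\hookrightarrow\mathcal S$ is a homotopy equivalence.
\end{lemma}

\parbf{Dunkl cones.}
Hermitian forms are linear in the first argument. Let $\Gamma$ be an irreducible finite complex reflection group on a Hermitian space $V$ of dimension $n$. Denote by $\mathcal H$ its set of mirrors and by $V^\circ$ their complement. For $H\in\mathcal H$ choose a unit normal $\nu_H$, and put $\alpha_H=\langle\cdot,\nu_H\rangle$ and $\pi_H=\alpha_H(\cdot)\,\nu_H$. By Schur's lemma,
\[k\sum_H\pi_H=\id,\qquad\text{where } k=n/|\mathcal H|.\]
Note that $k<1$ if $n\ge2$. Let $D$ be the standard connection on $V$. At $z\in V^\circ$ set
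\[\Phi_vw=\Phi(v,w)=k\sum_H\frac{\alpha_H(v)\,\alpha_H(w)}{\alpha_H(z)}\,\nu_H,\qquad \nabla^t=D-t\,\Phi .\]
Let $e(z)=z$ be the Euler field; note that $\Phi(e,v)=v$.

The next statement is proved in \cite[Sections 2 and 3]{CHL}. It combines Theorem~3.1 there with the existence of a flat Hermitian form for reflection arrangements.

\begin{theorem}\label{chl}
The connection $\nabla^t$ is flat and torsion-free. There are $\nabla^t$-parallel Hermitian forms $h_t$ on $TV^\circ$, depending smoothly on $t\in[0,1]$, with $h_0=\langle\cdot,\cdot\rangle$ and $h_t>0$ for $t<1$. If $n\ge2$, then $h_1\ge0$ and its kernel is spanned by $e$.
\end{theorem}

We often omit the index $t$. For $t<1$ put
\[a=1-t,\qquad R=e/a,\qquad f=h(R,R),\qquad B(v,w)=h(\Phi(v,w),e).\]
Then $\nabla R=\id$. So $h$ is a flat cone metric, $\sqrt f$ is the distance to the tip, and $f(\lambda z)=|\lambda|^{2a}f(z)$ for $\lambda\in\CC^*$. Write $\partial f$ and $D^2f$ for the first and second holomorphic derivatives of $f$. We have
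\begin{equation}\label{identities}
\begin{gathered}
\partial f(v)=h(v,R)=B(R,v),\qquad \partial_v\bar\partial_vf=h(v,v),\\
D^2f(v,v)=-\tfrac ta\, B(v,v).
\end{gathered}
\end{equation}

Let $X_t$ be the completion of the universal cover of $(V^\circ,h_t)$; thus $X_0=\Ram_\Gamma$. It is the Euclidean cone over $\Sigma_t$, the completion of the universal cover of $S_t=\{z\in V^\circ: f_t(z)=1\}$. If $n=1$, then $h_t$ is proportional to $|z|^{-2t}|dz|^2$, and $\Sigma_t=\RR$.

\section{Shrinking}

\begin{proposition}\label{shrink}
Let $d_t$, $t\in[0,1)$, be complete locally $\CAT(1)$ length metrics on a simply connected space $\Sigma$. Assume that
\begin{equation}\label{mono}
\tfrac{1-t}{1-s}\,d_s\le d_t\le d_s\qquad\text{for } s\le t,
\end{equation}
and that $d_t\le\varepsilon(t)\,d_0$, where $\varepsilon(t)\to0$ as $t\to1$. Then every $(\Sigma,d_t)$ is $\CAT(1)$, and $\Sigma$ is weakly contractible.
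\end{proposition}

\begin{proof}
Fix $\tau<1$ and two paths $\alpha,\beta$ with common ends and with $d_\tau$-lengths at most $\lambda<\pi$. Call $t\ge\tau$ \emph{good} if they are homotopic through paths of $d_t$-length $<\pi$.

Since $\Sigma$ is simply connected, $\alpha$ and $\beta$ are homotopic. Using broken geodesics, we can make the $d_0$-lengths in the homotopy bounded. Hence all $t$ close to $1$ are good.

Suppose that $t$ is good. The $d_t$-lengths of $\alpha$ and $\beta$ are at most $\lambda$. By Proposition~\ref{straight}(i) and (ii), they are homotopic through paths of $d_t$-length at most $\lambda$. By \eqref{mono}, every $s\in[\tau,t]$ with $\frac{1-s}{1-t}<\frac\pi\lambda$ is good. Finitely many such steps show that $\tau$ is good. By Proposition~\ref{straight}(ii) and (iii), $(\Sigma,d_\tau)$ is $\CAT(1)$.

Finally, a compact set has $d_t$-diameter $<\pi$ for $t$ close to $1$, so it contracts in $\Sigma$ along geodesics.
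\end{proof}

\section{Local structure of Dunkl cones}

The local splitting of Dunkl cones is known; see \cite{CHL,dBP}. We need its dependence on $t$ up to $t=1$, so we give a proof.

Assume $n\ge2$ and fix $p\in V\setminus\{0\}$. Let $L$ be the intersection of the mirrors through $p$, with $L=V$ if there are none. The reflections fixing $p$ generate a product of irreducible groups $\Gamma^i$ acting on the summands $V^i$ of $V=L\oplus V^1\oplus\dots\oplus V^r$. Note that $\dim V^i<n$.

The sum of $k\pi_H$ over the mirrors of $\Gamma^i$ equals $c_i$ times the projection to $V^i$, for some $c_i\in(0,1]$. If $c_i=1$, then all other mirrors contain $V^i$, which contradicts the irreducibility of $\Gamma$. So $c_i<1$. Denote by $h^i,f^i,R^i,X^i$ the objects associated with $\Gamma^i$ and the parameter $c_it$, and put $a_i=1-c_it$.

\begin{lemma}\label{local}
Near $p$ there are holomorphic coordinates $\Psi_t=(x,y_1,\dots,y_r)$ with values in $L\oplus V^1\oplus\dots\oplus V^r$, smooth in $t\in[0,1]$, such that $\Psi_t(p)=0$, $d_p\Psi_t=\id$, each mirror through $p$ is mapped to itself, and
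\begin{align}
h_t&=q_t\oplus\lambda_1h^1\oplus\dots\oplus\lambda_rh^r,\label{split}\\
f_t&=q_t(x+\tfrac pa,\,x+\tfrac pa)+\sum\nolimits_i\lambda_if^i(y_i)\qquad(t<1).\label{fsplit}
\end{align}
Here $q_t$ is a constant Hermitian form on $L$ and $\lambda_i=\lambda_i(t)>0$; both are smooth in $t\in[0,1]$. The kernel of $q_1$ is spanned by $p$.
\end{lemma}

\begin{proof}
\emph{The connection.} Put $y=z-p$ and write $\Phi=\Phi^p+\Phi'$, where $\Phi^p$ collects the mirrors through $p$. Then $\Phi'$ is holomorphic near $p$, and $D-t\Phi^p$ is the product of $D$ on $L$ and the connections of the $\Gamma^i$ with parameters $c_it$. The operator $K=\Phi^p_y$ is constant, equal to $0$ on $L$ and to $c_i$ on $V^i$. It commutes with every $\Phi^p_v$.

Consider the radial equations for an endomorphism field $A$ and a vector field $E$:
\[\nabla_yA=0,\quad A(p)=\id-tK;\qquad \nabla_yE=Ay,\quad E(p)=0.\]
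In degree $j\ge1$ their power series solutions require inverting $j-t\operatorname{ad}K$ and $j-tK$. These operators are invertible for $t$ in a complex neighborhood of $[0,1]$. So there are unique holomorphic solutions, holomorphic in $t$, and $E=y+O(|y|^2)$.

The $1$-form $\beta=\nabla A$ is covariantly closed and $\beta(y)=0$. So its covariant Lie derivative along $y$ vanishes. Expand $\beta$ into forms homogeneous under the dilations of $y$. The term of weight $0$ is $-t[\Phi^p,A(p)]=0$. The lowest non-zero term, of weight $j\ge1$, would be killed by $j-t\operatorname{ad}K$. Hence $\nabla A=0$. The same argument for $\beta=\nabla E-A$, with $j-tK$, gives $\nabla E=A$.

Thus $\nabla\nabla E=0$, and the flow of $E$ preserves $\nabla$. Since $\nabla E$ has no poles, $E$ is tangent to the mirrors. By Poincar\'e's theorem, there is a unique chart $\Psi_t$ with $\Psi_t(p)=0$ and $d_p\Psi_t=\id$ that takes $E$ to the Euler field; it is holomorphic in $t$. In this chart the mirrors and $\nabla$ are invariant under dilations. So they equal their blow-up limits at $p$, which are the linear mirrors and $D-t\Phi^p$.

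\parit{The metric.} It suffices to treat $t>0$. The holonomy around the circle $y_i\mapsto e^{\sqrt{-1}\theta}y_i$ is a scalar different from $1$ on $V^i$, and is trivial on the other summands. So the summands are $h_t$-orthogonal, and each single-valued parallel vector field is a constant vector in $L$.

The $i$-th block of $h_t$ differs from $h^i$ by a parallel endomorphism field on $(V^i)^\circ$. Such a field is scalar; this is clear if $\dim V^i=1$. Otherwise, apply the first part of the proof to $\Gamma^i$ at a point lying on just one mirror. In the resulting chart the field is constant, so it extends holomorphically to this point. By Hartogs' theorem it extends to $V^i$. It is invariant under dilations, hence constant. So it commutes with the projections $\pi_H$ of $\Gamma^i$ and is scalar. This proves \eqref{split}.

At $t=1$ the field $e$ is parallel, so in the chart it is the constant vector $p\in L$. This gives the kernel of $q_1$ and shows that $\lambda_i(1)>0$. For $t<1$ the field $R-x-\sum R^i$ is parallel, so it equals $p/a$. This proves \eqref{fsplit}.
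\end{proof}

Induction on $n$ and homogeneity give the following for $t<1$. The function $f_t(z)$ extends to $z\in V$, continuously in $(t,z)$, and is positive for $z\ne0$. On bounded sets $h_t\ge\const\cdot\langle\cdot,\cdot\rangle$. The completion of $(V^\circ,h_t)$ is $V$ with a proper metric. Near a point lying on just one mirror $H$,
\begin{equation}\label{codim1}
h_t\asymp|dz|^2+|\alpha_H|^{-2kt}|d\alpha_H|^2 .
\end{equation}

\begin{corollary}\label{locCAT}
If for each $p\ne0$ all the spaces $X^i$ are $\CAT(0)$, then $\Sigma_t$ is locally $\CAT(1)$.
\end{corollary}

\begin{proof}
Let $U$ be a small ball around $p$. The inclusion of $U\cap V^\circ$ into the complement of the mirrors through $p$ is a homotopy equivalence, and it factors through $V^\circ$. So $\pi_1(U\cap V^\circ)$ injects into $\pi_1V^\circ$. By \eqref{split} and \eqref{fsplit}, near a point over $p$ the space $\Sigma_t$ is isometric to an open set in the link of the $\CAT(0)$ cone $L\times X^1\times\dots\times X^r$. This link is $\CAT(1)$.
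\end{proof}

\section{The Hessian inequality}

\begin{theorem}\label{hessian}
For every $t\in[0,1)$ and every vector $v$ tangent to $V^\circ$,
\[|B(v,v)|\le h(v,v).\]
Equivalently, for $t>0$ we have $|D^2f(v,v)|\le\frac ta\,h(v,v)$.
\end{theorem}

The second inequality is an equality for $|\ell|^{2a}$, if $\ell$ is a linear function and $h$ is replaced by the Levi form of $|\ell|^{2a}$. The proof shows, in effect, that on a generic complex line $f$ is a positive superposition of such functions. The sign comes from a form of Riemann's bilinear relations.

\begin{proof}
For $n=1$ we have equality, so let $n\ge2$. By continuity we may assume that $t>0$, that $v\in V^\circ$, and that the line $z+\zeta v$, $\zeta\in\CC$, meets the mirrors one at a time, at points $\zeta_1,\dots,\zeta_N$. Put
\[u(\zeta)=f(z+\zeta v),\qquad \rho=u_{\zeta\bar\zeta}=h(v,v).\]
By \eqref{fsplit}, near $\zeta_j$ the function $u$ has the form $u_0+|\zeta-\zeta_j|^{2-2kt}u_1$ with smooth $u_0,u_1$. So its distributional second derivatives are locally integrable. By homogeneity, they are $O(|\zeta|^{2a-2})$ at infinity.

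\parit{Step 1.} We claim that for each $\xi\ne\zeta_1,\dots,\zeta_N$,
\begin{equation}\label{super}
\mathrm{p.v.}\int_\CC\frac{\rho(\zeta)-\rho(\xi)}{|\zeta-\xi|^{2+2a}}\le0 .
\end{equation}
Consider the trivial bundle with fiber $V$ over $\CC\setminus\{\xi,\zeta_1,\dots,\zeta_N\}$, with the flat connection $\nabla-a\,d\zeta/(\zeta-\xi)$ and the parallel metric $|\zeta-\xi|^{-2a}h$. Write $d=\partial+\bar\partial$ for the covariant differential.

This bundle has no non-zero square-integrable holomorphic $1$-forms. Indeed, let $w(\zeta)\,d\zeta$ be one. On bounded sets the metric dominates a constant metric, so $w$ extends to an entire function. At infinity the metric is comparable to $|\zeta|^{-2t-2a}\langle\cdot,\cdot\rangle=|\zeta|^{-2}\langle\cdot,\cdot\rangle$. Therefore $w=0$.

It follows that the forms $\partial s$, for smooth compactly supported sections $s$, are dense among the square-integrable $(1,0)$-forms. If $\eta$ is a smooth closed square-integrable $1$-form, then Stokes' formula gives
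\[(\eta^{1,0},\partial s)=(\eta^{0,1},\bar\partial s),\qquad\|\partial s\|=\|\bar\partial s\|.\]
Hence
\begin{equation}\label{hodge}
\|\eta^{1,0}\|\le\|\eta^{0,1}\|.
\end{equation}

The form $\omega=v\,d\zeta/(\zeta-\xi)$ is closed, and $|\omega|^2=\rho\,|\zeta-\xi|^{-2-2a}$. It is square-integrable away from $\xi$, including the points $\zeta_j$ and infinity. Near $\xi$, in a parallel orthonormal frame,
\[\omega=\sum_{j\ge0}b_j(\zeta-\xi)^{j-1-a}d\zeta=d\varphi,\qquad
\varphi=\sum_{j\ge0}\frac{b_j(\zeta-\xi)^{j-a}}{j-a}.\]
Here $|b_0|^2=\rho(\xi)$, and $\varphi$ is a single-valued section of the bundle. Let $\chi$ be a cutoff function supported in the $\varepsilon$-disc around $\xi$ and equal to $1$ near $\xi$. Apply \eqref{hodge} to $\eta=\omega-d(\chi\varphi)$. On the disc $\eta=d((1-\chi)\varphi)$, so Stokes' formula gives
\[0\ge\|\eta^{1,0}\|^2-\|\eta^{0,1}\|^2
=\int_{|\zeta-\xi|>\varepsilon}\frac{\rho(\zeta)}{|\zeta-\xi|^{2+2a}}
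+\pi\sum_{j\ge0}\frac{|b_j|^2\varepsilon^{2(j-a)}}{j-a}.\]
The term with $j=0$ equals $-\rho(\xi)\int_{|\zeta-\xi|>\varepsilon}|\zeta-\xi|^{-2-2a}$. The sum of the other terms tends to $0$ with $\varepsilon$. This proves \eqref{super}.

\parit{Step 2.} Inequality \eqref{super} says that $(-\Delta)^a\rho\ge0$ away from the points $\zeta_j$. These points carry no singular part of $(-\Delta)^a\rho$. Indeed, cut $\rho$ near $\zeta_j$ by a dyadic partition of unity. By scaling, the fractional Laplacian of the piece at scale $2^{-l}$ has $L^1$-norm $O(2^{-l(2-2kt-2a)})$. These norms are summable, because $2-2kt-2a=2t(1-k)>0$.

So $(-\Delta)^a\rho$ is a non-negative measure. Since $\rho\ge0$ and $\rho\to0$ at infinity, the Riesz decomposition theorem \cite[Chapter I, \S6]{landkof} gives a measure $\mu\ge0$ such that
\[\rho(\zeta)=\int|\zeta-\xi|^{2a-2}\,d\mu(\xi).\]
Set
\[\psi(\zeta)=-\frac ta\int\frac{|\zeta-\xi|^{2a}}{(\zeta-\xi)^2}\,d\mu(\xi);\]
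then $|\psi|\le\frac ta\rho$. The two kernels are the $\zeta\bar\zeta$- and $\zeta\zeta$-derivatives of $|\zeta-\xi|^{2a}/a^2$. Therefore, as distributions, $\psi_{\bar\zeta}=\rho_\zeta=(u_{\zeta\zeta})_{\bar\zeta}$. So $u_{\zeta\zeta}-\psi$ is an entire function. It tends to $0$ at infinity, hence vanishes. Thus $|u_{\zeta\zeta}|\le\frac ta\rho$, and it remains to use \eqref{identities}.
\end{proof}

\section{The shrinking isotopy}

In this section $n\ge2$, and a dot denotes the derivative in $t$.

Locally on $V^\circ$ choose parallel orthonormal frames depending smoothly on $t\in[0,1)$. Let $F=F_t$ be the vector of components of $R$. Since $\nabla R=\id$, it is an isometric chart with values in $\CC^n$, and $f=|F|^2$. We identify tangent spaces with $\CC^n$ by $dF$. Put
\[M=d\dot F\circ(dF)^{-1},\qquad P=\tfrac12(M+M^*),\qquad\Theta=\tfrac12(M-M^*).\]
For constant vectors $v,w$ we have $\partial_v(dF(w))=-t\,dF(\Phi_vw)$, and also $F=dF(e)/a$. Differentiating these identities in $t$ gives
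\[\partial_vM=-\Phi_v,\qquad\dot F=(M+\tfrac1a)F.\]
Since $\dot h=2h(P\cdot,\cdot)$, the operator $P$ does not depend on the frames. So
\[Z=-(P+\tfrac1a)R\]
is a time-dependent vector field on $V^\circ$. Along its trajectories $\frac d{dt}F=\Theta F$. In particular, $f_t$ is constant along them.

The derivative of $\Theta$ in the real direction $v$ is $-\frac12(\Phi_v-\Phi_v^*)$, and $\Phi_vR=v/a$. If a tangent vector $v$ is carried by the flow of $Z$, we get
\begin{equation}\label{rate}
\tfrac d{dt}h(v,v)=2\Re\langle(\partial_v\Theta)F,v\rangle=-\tfrac1a\bigl(h(v,v)-\Re B(v,v)\bigr).
\end{equation}
By Theorem~\ref{hessian}, this lies between $-\frac2ah(v,v)$ and $0$.

\begin{lemma}\label{complete}
Every trajectory of $Z$ is defined for all $t\in[0,1)$.
\end{lemma}

\begin{proof}
Let $\delta_t(z)$ be the $h_t$-distance from $z$ to the union of the mirrors. Fix $\tau\in(0,1)$ and $z_0\in V^\circ$, and put $\delta=\delta_\tau(z_0)$. We construct a smooth upper bound for $\delta_t(z)$ near $(\tau,z_0)$, which is exact at $(\tau,z_0)$ and whose derivative there along the trajectory is at most $\delta/a$ in absolute value.

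Let $\sigma\colon[0,\delta]\to V$ be a unit-speed shortest path from the union of the mirrors to $z_0$, and put $p=\sigma(0)$. If $p=0$, the function $\sqrt f$ will do. Otherwise use Lemma~\ref{local} at $p$. Near $p$ the path $\sigma$ is a ray
\[x=0,\qquad y_i=s^{1/a_i}y_i^0,\qquad y_i^0\in(V^i)^\circ.\]
Choose $F=(F',F'')$ along $\sigma$ according to the splitting \eqref{split}. Thus $F'$ is an affine function of $x$, and $F''=G_t(y_1,\dots,y_r)$, where $G_t$ is a product of flat charts. Then $F(\sigma(s))=F(p)+sw$, where $F(p)=(F'(p),0)$ and $w=(0,w'')$ is a unit vector.

For $(t,z)$ near $(\tau,z_0)$, the segment from $F_t(z)$ to $(F'_t(z),0)$ is the image of a path ending on the mirrors. This follows from Lemma~\ref{local} near $p$, and from compactness along the rest of $\sigma$. So $\delta_t(z)\le|F''_t(z)|$, with equality at $(\tau,z_0)$.

The derivative of $|F''|$ along the trajectory at $(\tau,z_0)$ is $b(\delta)$, where $b(s)=\Re\langle\Theta F,w\rangle$ is evaluated at $\sigma(s)$. Since $\Theta$ is skew-Hermitian, \eqref{rate} gives $|b'|\le1/a$. It remains to show that $b(s)\to0$ as $s\to0$. We have
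\[2b(s)=\Re\langle MF(p),w\rangle-\Re\langle Mw,F(p)\rangle .\]

The second term is bounded by a constant times $|\frac d{ds}\dot F'(\sigma(s))|$. It tends to $0$, because $\dot F'$ is holomorphic at $p$ and $a_i<1$.

The first term is bounded by a derivative of $\dot F''=\dot G(y)+dG(\dot y)$ in a fixed $x$-direction, that is, by $|dG(\partial_x\dot y)|$. The set $\{y_i=0\}$ is an intersection of mirrors, so it does not depend on $t$. Hence the holomorphic map $\dot y_i$ vanishes on it, and $\partial_x\dot y_i=O(|y_i|)$. Along the ray, the $i$-th block of $dG$ is $O(|y_i|^{a_i-1})$ by homogeneity. So the first term tends to $0$ as well.

The function $\delta_t(z)$ is upper semicontinuous by these bounds. It is lower semicontinuous, since closed balls around $z$ of radius less than $\delta_t(z)$ are compact in $V^\circ$. It follows that $\log\delta_t$ is locally Lipschitz along a trajectory for $t>0$, with derivative at most $1/a$ in absolute value.

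Suppose that a trajectory ceases to exist at a time $T\in[0,1)$. Since $f_t$ is constant along it, it has a limit point $p\ne0$ as $t\to T$, and $p$ must lie on a mirror. But near $p$ we have $\delta_t^2\le\sum\lambda_if^i(y_i)$. So $\delta_t$ is not bounded away from $0$, a contradiction.
\end{proof}

\begin{lemma}\label{end}
There is a constant such that for all $t$ close to $1$,
\[|B(v,v)|\le\const\cdot a\cdot h(v,v)\qquad\text{whenever } h(v,R)=0.\]
\end{lemma}

\begin{proof}
By \eqref{identities}, we have to show that $|D^2f(v,v)|\le\const\cdot h(v,v)$ when $\partial f(v)=0$. By homogeneity and compactness, it suffices to work near a point $p\ne0$. All constants below are independent of $t$.

Use Lemma~\ref{local}, and write $v_L,v_i$ for the components of a vector in the chart $\Psi_t$. Consider the auxiliary flat metric $g=|dx|^2\oplus h^1\oplus\dots\oplus h^r$. It remains non-degenerate at $t=1$, because $c_i<1$. Since $q_1(\cdot,p)=0$, the linear form $\ell_t=q_t(\cdot,p)/a$ is smooth up to $t=1$. By \eqref{fsplit},
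\begin{align}
\partial f(v)&=q_t(v_L,x)+\ell_t(v_L)+\sum\nolimits_i\lambda_ih^i(v_i,R^i),\label{df}\\
D^2f(v,v)&=\sum\nolimits_i\lambda_iD^2f^i(v_i,v_i)+\partial f(T(v,v)).\label{ddf}
\end{align}
Here $T=(d\Psi_t)^{-1}D^2\Psi_t$ is a holomorphic tensor near $p$. By \eqref{df}, $|\partial f(v)|\le\const\cdot|v|_g$. By Theorem~\ref{hessian} for the groups $\Gamma^i$, the sum in \eqref{ddf} is at most $\const\cdot|v|_g^2$ in absolute value.

\parit{The tensor $T$ is $g$-bounded.} The function $|T|_g^2$ is plurisubharmonic off the mirrors, since $g$ is flat and K\"ahler. The chart preserves each mirror $H\ni p$, so $T(v,v)\in H$ at points of $H$ for $v\in H$. Therefore
\[|\alpha_H(T(v,v))|\le\const\cdot\bigl(|\alpha_H(z)|\,|v|^2+|\alpha_H(v)|\,|v|\bigr).\]
The metric $g$ satisfies \eqref{codim1}, so $|T|_g$ is bounded near every point lying on just one mirror.

Fix $w\in V^\circ$ and a small $\varepsilon>0$. For $z$ near $p$, the boundaries of the discs $\{z+\zeta w:|\zeta|\le\varepsilon\}$ stay in a compact subset of $V^\circ$. For generic $z$ the disc meets the mirrors one at a time, so $|T|_g^2$ extends to a subharmonic function on it. The maximum principle bounds $|T|_g$ near $p$, uniformly in $t$. We conclude that
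\begin{equation}\label{bound}
|D^2f(v,v)|\le\const\cdot|v|_g^2 .
\end{equation}

\parit{We have $\ell_1(p)\ne0$.} By \eqref{fsplit}, $af_t$ tends to $\ell_1(p)$ near $p$ as $t\to1$. So $\lim af_t$ is locally constant on $V\setminus\{0\}$, hence constant. Suppose it is zero. Then, by \eqref{fsplit}, $f_t$ converges to a continuous $\CC^*$-invariant function on $V\setminus\{0\}$ whose Levi form on $V^\circ$ is $h_1$. This limit is a plurisubharmonic function on the projective space, so it is constant. This contradicts $h_1\ne0$.

\medskip
It follows that $q_t+|\ell_t|^2$ is uniformly positive definite for $t$ near $1$. If $\partial f(v)=0$, then \eqref{df} and the Cauchy--Schwarz inequality give $|\ell_t(v_L)|\le\const\cdot|v|_h$. Hence $|v|_g\le\const\cdot|v|_h$, and the lemma follows from \eqref{bound}.
\end{proof}

\begin{proposition}\label{family}
The spaces $\Sigma_t$, $t\in[0,1)$, can be identified so that their metrics $d_t$ satisfy \eqref{mono}, and $d_t\le\varepsilon(t)\,d_0$ with $\varepsilon(t)\to0$ as $t\to1$.
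\end{proposition}

\begin{proof}
By Lemma~\ref{complete}, the flow of $Z$ gives diffeomorphisms $S_0\to S_t$. Integrating \eqref{rate}, we get \eqref{mono} for the pulled-back Riemannian metrics. It passes to universal covers and their completions.

A vector tangent to $S_t$ has the form $v=v'+\sqrt{-1}\,\lambda R$, with $\lambda$ real and $h(v',R)=0$. By \eqref{identities} and Lemma~\ref{end}, for $t$ near $1$,
\[h(v,v)-\Re B(v,v)=h(v',v')-\Re B(v',v')+2\lambda^2f\ge\tfrac12h(v,v).\]
So \eqref{rate} gives $\frac d{dt}\log h(v,v)\le-\frac1{2(1-t)}$. The integral of the right-hand side diverges at $t=1$.
\end{proof}

\section{Complex actions}

\begin{theorem}\label{cones}
For every irreducible finite complex reflection group and every $t\in[0,1)$, the cone $X_t$ is $\CAT(0)$ and its link $\Sigma_t$ is weakly contractible.
\end{theorem}

\begin{proof}
Use induction on $n$, for all $t$ at once. If $n=1$, then $\Sigma_t=\RR$. If $n\ge2$, then by the induction hypothesis and Corollary~\ref{locCAT} all $\Sigma_t$ are locally $\CAT(1)$, and hence simply connected. By Propositions~\ref{family} and~\ref{shrink}, they are $\CAT(1)$ and weakly contractible. The cone over a $\CAT(1)$ space is $\CAT(0)$.
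\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Every rotation in $\Gamma$ is a complex reflection. So the hyperlines through a point are the mirrors of a product of irreducible finite complex reflection groups $\Gamma^1,\dots,\Gamma^r$. As in Corollary~\ref{locCAT}, the local fundamental group injects into $\pi_1W_\Gamma$. Hence $\Ram_\Gamma$ is locally isometric to products
\[\CC^j\times\Ram_{\Gamma^1}\times\dots\times\Ram_{\Gamma^r}.\]
These are $\CAT(0)$ by Theorem~\ref{cones} with $t=0$. Since $\Ram_\Gamma$ is complete and simply connected, the Cartan--Hadamard theorem gives (a).

Triangulate $\RR^{2n}$ linearly so that the hyperlines are subcomplexes, and lift the triangulation to $\Ram_\Gamma$. The link of a simplex over a hyperline is a join of a possibly empty sphere with the links of $\Ram_{\Gamma^1},\dots,\Ram_{\Gamma^r}$, where $r\ge1$. The latter links are weakly contractible polyhedra, so the join is contractible. Lemma~\ref{allcock} gives (b).
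\end{proof}

\section{Real actions}

If $\Gamma$ is finite, then $\Ram_\Gamma$ is a cone, so part (b) of the conjecture says that $W_\Gamma$ is aspherical. The next proposition extends the gluing argument used for real reflection groups in \cite{PP}.

\begin{proposition}\label{walls}
Let $\Gamma<\mathrm{SO}(m)$ be a finite group normalized by a real reflection $s$. Let $C$ be a chamber of the group generated by all reflections in $s\Gamma$, and let $\Gamma_C$ be its stabilizer in $\Gamma$. If the ramification conjecture holds for $\Gamma_C$, then it holds for $\Gamma$.
\end{proposition}

\begin{proof}
The group $\Gamma\cup s\Gamma$ preserves the hyperlines and permutes the chambers transitively. A product of two of its reflections lies in $\Gamma$, so every face of codimension $2$ of a chamber lies in a hyperline.

A rotation fixing an interior point of $C$ belongs to $\Gamma_C$. Suppose that a rotation fixes a relative interior point of a facet $F$ of $C$. Then it fixes the normal of $F$; otherwise its product with the reflection in $F$ would be a second reflection fixing that point. So it belongs to the stabilizer $\Gamma_F$ of $F$ in $\Gamma_C$.

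Put $C^\circ=C\cap W_\Gamma$ and $F^\circ=F\cap W_\Gamma$. The groups $\Gamma_C$ and $\Gamma_F$ fix relative interior points of $C$ and $F$, respectively. Scaling towards these points shows that $C^\circ\subset W_{\Gamma_C}$ and $F^\circ\subset W_{\Gamma_F}$ are homotopy equivalences. The second inclusion factors through the first, so $F^\circ$ is a homotopy retract of $C^\circ$. Thus $W_\Gamma$ is a graph of aspherical spaces with $\pi_1$-injective edge maps. It is therefore aspherical, which is (b).

Let $Q$ be the closure of the inverse image of $C^\circ$ in $\Ram_{\Gamma_C}$. Let $\phi$ be minus the sum of the logarithms of the distances to the walls of $C$. Since $\phi$ is convex, the map
\[J_\varepsilon=(\id+\varepsilon\operatorname{grad}\phi)^{-1}\]
is a $1$-Lipschitz diffeomorphism from $\RR^m$ to the interior of $C$. It is $\Gamma_C$-equivariant, so it preserves the complement of the hyperlines. It lifts to $1$-Lipschitz maps $\Ram_{\Gamma_C}\to Q$ that tend to the identity on $Q$ as $\varepsilon\to0$. So $Q$ is convex, hence $\CAT(0)$, and it is the completion of the universal cover of $C^\circ$.

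The closure of each lift of $F^\circ$ is convex in $Q$ for the same reason. Here one first forgets the hyperlines that do not belong to $\Gamma_F$, then projects orthogonally to the wall of $F$, and then applies the map $J_\varepsilon$ constructed for $F$.

The space $\Ram_\Gamma$ is the completion of a tree of copies of $Q$ glued along these convex sets. Reshetnyak's gluing theorem, applied to finite subtrees, gives (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{real}]
By \cite[Theorem 1]{LM}, an irreducible finite rotation group in dimension $m\ge9$ is of one of three types.

The first type consists of orientation-preserving subgroups of real reflection groups, treated in \cite{PP}. The second consists of complex reflection groups, treated in Theorem~\ref{main}.

A group $\Gamma$ of the third type acts on $\CC^l$ and depends on $b\in\{1,2\}$ and an integer $d$ with $bd\ge3$. Its elements permute the coordinates, conjugate an even number of them, and multiply them by $bd$-th roots of unity whose product is a $d$-th root of unity. It is normalized by the conjugation $s$ of the first coordinate. The reflections in $s\Gamma$ are the maps $z_j\mapsto\theta\bar z_j$ with $\theta^d=1$. So a chamber $C$ is a product of $l$ sectors of angle $\pi/d$.

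If $b=1$, then $\Gamma_C$ is the symmetric group permuting the coordinates, and Theorem~\ref{main} applies to it. If $b=2$, then $\Gamma_C$ consists of permutations composed with an even number of reflections in the bisectors of the sectors. This group is normalized by one such reflection. Its chamber is a product of half-planes, whose stabilizer is again the symmetric group. Applying Proposition~\ref{walls} once or twice finishes the proof.
\end{proof}

The same argument covers the imprimitive groups of the third type in dimensions $6$ and $8$. It also covers the five groups in \cite[Theorem 1(iv)]{LM}, for which $\Gamma_C$ has at most one hyperline. This leaves the irreducible groups mentioned in Section~2.

\end{document}
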